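\documentclass[a4paper]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\title{Freiman's theorem in a nilpotent group of arbitrary step}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\pl}{\mathsf{pl}}
\newcommand{\qp}{\mathsf{qp}}
\newcommand{\ord}{\mathrm{ord}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}
\maketitle

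\begin{abstract}
We show that a $K$-approximate subgroup $A$ of a nilpotent group is covered by $\exp(\log^{O(1)}2K)$ translates of a coset nilprogression of rank and step $O(\log K)$ and cardinality at most $\exp(\log^{O(1)}2K)|A|$. No constant depends on the step of the ambient group. We also reduce the rank in Tointon's nilpotent Freiman theorem to $K\log^{O(1)}2K$, again with an absolute implied constant.
\end{abstract}
\tableofcontents

\section{Introduction}
Freiman's theorem, in the form given to it by Green and Ruzsa \cite{green-ruzsa}, describes sets of small doubling in an abelian group in terms of finite subgroups and progressions. Sanders \cite{sanders} proved it with quasipolynomial bounds. In this paper we obtain bounds of the same shape in all nilpotent groups at once. Throughout, $K\ge2$ and logarithms of real numbers are to base $2$.

\begin{definition}[Approximate group]
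A finite symmetric subset $A$ of a group is a \emph{$K$-approximate group} if it contains the identity and $A^2$ is covered by $K$ left translates of $A$.
\end{definition}

\begin{definition}[Coset nilprogression]
Given group elements $x_1,\ldots,x_d$ and $L\in\N^d$, let $P^*(x;L)$ be the set of values of words in which the letters $x_i^{\pm1}$ occur at most $L_i$ times in total, for each $i$. If the $x_i$ normalise a finite subgroup $H$, and generate a nilpotent group of step at most $s$ modulo $H$, then $HP^*(x;L)$ is a \emph{coset nilprogression} of rank $d$ and step at most $s$.
\end{definition}

Extending the torsion-free result of Breuillard and Green \cite{bg}, Tointon \cite[Theorem 1.5]{nilp.frei} showed that a $K$-approximate subgroup $A$ of an $s$-step nilpotent group lies in a coset nilprogression of rank $K^{O_s(1)}$, which in turn lies in $A^{K^{O_s(1)}}$. He later \cite{polylog} lowered the rank to $e^{O(s^2)}K\log^{O(s)}2K$. He also showed there that $A$ is covered by $\exp(e^{O(s^2)}\log^{O(s)}2K)$ translates of a coset nilprogression of rank $e^{O(s^2)}\log^{O(s)}2K$ and cardinality at most $\exp(K^{e^{O(s)}})|A|$.

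Much less is known uniformly in $s$. The best effective result of which we are aware \cite[Corollary 1.4]{resid} uses $\exp(K^{O(1)})$ translates of a coset nilprogression of rank $\exp\exp(K^{O(1)})$ and step $K^6$. Breuillard, Green and Tao \cite[Theorem 2.12]{bgt} obtain rank $O(\log K)$ in any group, but with no explicit bound on the number of translates. Our main result is as follows. Here and below, implied constants without subscripts are absolute.

\begin{theorem}\label{thm:main}
Let $A$ be a $K$-approximate subgroup of a nilpotent group. Then there is a coset nilprogression $HP$ of rank and step $O(\log K)$ such that
\[
|HP|\le\exp(\log^{O(1)}2K)|A|
\]
and $A$ is covered by $\exp(\log^{O(1)}2K)$ left translates of $HP$.
\end{theorem}

\begin{remark}
The bounds on the rank and step have the right order, however many translates one allows in terms of $K$. For the rank, consider large cubes in $\Z^d$. For the step, let $t$ act on $\Z^d$ by $e_i\mapsto e_i+e_{i+1}$, where $e_{d+1}=0$, and symmetrise the set $\{t^av:|a|\le N,|v_i|\le N^{2i}\}$ in $\Z\ltimes\Z^d$. For large $N$ this is an $e^{O(d)}$-approximate group. If $O_d(1)$ cosets of a subgroup cover it, then that subgroup contains non-trivial powers of $t$ and of each $e_i$, and so has step $d$.
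\end{remark}

At the price of a polylogarithmic rank we can also locate the coset nilprogression inside a power of $A$.

\begin{theorem}\label{thm:power}
Let $A$ be a $K$-approximate subgroup of a nilpotent group of step at most $s$, where $s\ge2$. Then there is a coset nilprogression $HP$ of rank and step at most $\log^{O(1)}2K$ that satisfies the cardinality and covering bounds of Theorem \ref{thm:main}, and for which $H\subset A^4$ and $HP\subset A^m$, where
\[
m\le\min\left\{(\log2K)^{s^{O(1)}},\ \exp(\log^{O(1)}2K)\right\}.
\]
\end{theorem}

In \cite{polylog} the corresponding containment is $H\subset A^{K^{e^{O(s)}}}$, although there $H$ is normalised by the whole of $A$. Theorem \ref{thm:power} gives the following sharpening of \cite[Theorem 1.5]{nilp.frei}, in which $\overline P(x;L)$ is the nilpotent progression defined in \cite[Appendix A]{nilp.frei}.

\begin{corollary}\label{cor:contain}
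Let $A$ be a $K$-approximate subgroup of an $s$-step nilpotent group. Then there exist a subgroup $N$ normalised by $A$, elements $y_1,\ldots,y_d$ with $d\le K\log^{O(1)}2K$, and lengths $L\in\N^d$ such that
\[
A\subset NP^*(y;L)\subset N\overline P(y;L)\subset A^{K^{O_s(1)}}.
\]
\end{corollary}

The set $\{0,\pm e_1,\ldots,\pm e_n\}\subset\Z^n$ shows that this rank is optimal up to the logarithmic factor. We can also weaken the hypothesis on the ambient group.

\begin{corollary}\label{cor:resid}
Theorem \ref{thm:main} holds in every residually nilpotent group.
\end{corollary}

\begin{remark}
We do not compute the exponents $O(1)$, which are large. In particular we do not match the bound $\exp(O(\log K\log\log K))$ obtained by Raghavan \cite{raghavan} for convex progressions in abelian groups. Fully polynomial bounds should not be expected with the present notion of progression, in view of the abelian example of Lovett and Regev \cite{lovett-regev}. We have also not been able to arrange that $HP\subset A^{O(1)}$.
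\end{remark}

The arguments of \cite{nilp.frei,polylog} induct on the step, and each stage multiplies the rank. Here the losses are added instead. The first half of the proof establishes a purely algebraic statement.

\begin{theorem}\label{thm:subgroup}
Let $A$ be a $K$-approximate subgroup of a nilpotent group. Then there are subgroups $H\lhd\Gamma$ such that $H\subset A^4$, the group $\Gamma/H$ has a central series with at most $\log^{O(1)}2K$ factors, all cyclic, and $A$ is covered by $\exp(\log^{O(1)}2K)$ left cosets of $\Gamma$.
\end{theorem}

Its proof follows the plan of \cite{resid}, which builds on \cite{nfdl}. In Section \ref{sec:series} we construct a short series whose factors are alternately finite and central, and in Section \ref{sec:step} we move the finite factors to the bottom. In \cite{resid} the power of $A$ needed to contain them deteriorates at every move. The new ingredient is a density-increment argument, given in Section \ref{sec:dense}, that resets this power each time.

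In the second half we pass to a Lie ring (Section \ref{sec:lie}), as was done in the torsion-free setting in \cite{bg,fkp}. The key point, proved in Section \ref{sec:growth}, is that a large piece of $A^2$ and all of its Lie brackets have polynomial \emph{additive} growth. We prove this along the derived series, which is short enough that a constant factor may be lost at each term. A single application of Sanders's theorem then produces a progression. We reduce its rank in Section \ref{sec:rank} and conclude in Section \ref{sec:conclusion}. Some Lie identities are proved in Appendix \ref{sec:identities}.

\section{Tools from the literature}\label{sec:tools}
We write $\pl$ for any quantity bounded by $\log^{O(1)}2K$, and $\qp$ for any quantity bounded by $\exp(\log^{O(1)}2K)$. For another parameter $K'$ we write $\pl(K')$ and $\qp(K')$. Note that $\qp^{\pl}=\qp$ and $\pl(\qp)=\pl$. Translates and cosets are on the left unless we say otherwise, and $[B:\Gamma]$ is the number of cosets of a subgroup $\Gamma$ that meet a set $B$.

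The following standard facts will often be used without comment; see \cite[\S2]{resid} and \cite[\S2]{polylog}.

\begin{lemma}\label{lem:standard}
Let $A$ be a $K$-approximate group, let $B$ be a finite symmetric set, and let $\Gamma'\le\Gamma$ be subgroups.
\begin{enumerate}
\item If $Y$ is covered by $t$ translates of $B$ then $Y\cap\Gamma$ is covered by $t$ translates of $B^2\cap\Gamma$. In particular $A^n\cap\Gamma$ is covered by $K^{n-1}$ translates of $A^2\cap\Gamma$, which is a $K^3$-approximate group.
\item $B$ is covered by $[B:\Gamma]$ translates of $B^2\cap\Gamma$. In particular $[A:\Gamma']\le[A:\Gamma][A^2\cap\Gamma:\Gamma']$.
\item We have $[A:\Gamma]\,|A^n\cap\Gamma|\le K^n|A|$.
\item \textup{(Ruzsa)} If $|YB|\le t|B|$ then $Y$ is covered by $t$ translates of $B^2$.
\end{enumerate}
\end{lemma}

In an abelian group, a \emph{progression} of rank $d$ is a set $\{\sum_{i=1}^dl_iv_i:|l_i|\le L_i\}$.

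\begin{theorem}[Sanders {\cite[Theorem 1.1]{sanders}}]\label{thm:sanders}
If $B$ is a finite subset of an abelian group and $|B+B|\le K|B|$, then there are a finite subgroup $C$ and a progression $P$ of rank at most $\pl$ such that $C+P\subset2B-2B$ and $|C+P|\ge|B|/\qp$.
\end{theorem}

Write $P_\ord(x;L)=\{x_1^{l_1}\cdots x_d^{l_d}:|l_i|\le L_i\}$. The next result is \cite[Proposition C.1]{nilp.frei}, with the explicit exponent recorded in \cite[\S1]{polylog}.

\begin{prop}\label{prop:equiv}
For elements $x_1,\ldots,x_d$ of an $s$-step nilpotent group we have $P^*(x;L)\subset\overline P(x;L)\subset P_\ord(x;L)^{(96s)^{s^2}d^s}$.
\end{prop}

Our main combinatorial tool combines the almost-periodicity argument of Croot and Sisask \cite{cs} with the covering argument of Chang \cite{chang}, in the manner of Sanders \cite{sanders}. We include the proof since we need it in non-abelian groups.

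\begin{lemma}\label{lem:core}
Let $A$ be a $K$-approximate group, let $c\in\N$ and put $m=\lceil10^4c\log K\rceil$. There are a symmetric set $S$ with $1\in S\subset A^2$ and an integer $k\le(c\log2K)^{O(1)}$ with the following properties.
\begin{enumerate}
\item We have $S^m\subset A^4$ and $|S|\ge2^{-k}|A|$, and $A^8$ is covered by $2^k$ translates of $S^2$. In particular $S^2$ is a $2^k$-approximate group.
\item Every subgroup $\Gamma$ satisfies $[A:\langle S^2\cap\Gamma\rangle]\le2^k[A:\Gamma]$.
\item Let $x_1,\ldots,x_n\in S^c$ and put $W_j=\{1,x_1\}\cdots\{1,x_j\}$, with $W_0=\{1\}$. If $x_j\notin W_{j-1}^{-1}S^2W_{j-1}$ for every $j$ then $n\le k$.
\end{enumerate}
\end{lemma}

We call such a set $S$ a \emph{$c$-core} of $A$, and reserve the letter $k$ for the accompanying integer.

\begin{proof}
Let $\phi=\E_{a\in A}1_{aA^2}$, which equals $1$ on $A$ and is supported on $A^3$. For $\mathbf a\in A^u$ put $\phi_{\mathbf a}=\frac1u\sum_i1_{a_iA^2}$, and let $p=\lceil\log2K^2\rceil$. Hoeffding's inequality gives $\E_{\mathbf a}\|\phi_{\mathbf a}-\phi\|_p^p\le O(p/u)^{p/2}K^2|A|$. Hence, for some $u=O(m^2p)$, at least half of all tuples satisfy $\|\phi_{\mathbf a}-\phi\|_p\le|A|^{1/p}/4m$.

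By pigeonholing the products $t\mathbf a\in(A^2)^u$, with $t\in A$ and $\mathbf a$ such a tuple, we find $\mathbf b$ and a set $T\subset A$ with $|T|\ge|A|/2K^u$ such that $\|t\phi-\phi_{\mathbf b}\|_p\le|A|^{1/p}/4m$ for all $t\in T$. Put $S=T^{-1}T$. If $g\in S^m$ then $\|g\phi-\phi\|_p\le|A|^{1/p}/2$, so $g\phi$ does not vanish on $A$, and so $g\in A^4$. Take $k=\lceil2\log(K^9|A|/|S|)\rceil$. The rest of (i) follows from Ruzsa's lemma.

Part (ii) follows from Lemma \ref{lem:standard}(iii) and the bound
\begin{equation}\label{eq:slice}
|S^2\cap\Gamma|\ge\frac{|S|}{[S:\Gamma]}\ge\frac{|S|}{K[A:\Gamma]}.
\end{equation}
In (iii), the sets $SW_{j-1}$ and $SW_{j-1}x_j$ are disjoint, so
\[
2^n|S|\le|S^{cn+1}|\le K^{4cn/m+5}|A|\le2^{n/2}K^5|A|.\qedhere
\]
\end{proof}

\begin{definition}[Length]
Let $N\le M$ be normal subgroups of $\Gamma$. We say that $M/N$ has \emph{length at most $r$ in $\Gamma$} if there are normal subgroups $N=N_0\le\ldots\le N_r=M$ of $\Gamma$ with each $N_i/N_{i-1}$ cyclic and central in $\Gamma/N_{i-1}$. The length of a group is its length in itself.
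\end{definition}

Length is subadditive, and does not increase when we intersect with a subgroup of $\Gamma$. A group of length $r$ has step at most $r$, and its sections of exponent $n$ have order at most $n^r$.

\section{An alternating normal series}\label{sec:series}
The following is \cite[Proposition 3.1]{resid} with the approximate group replaced by a core. This shortens the series from polynomial to polylogarithmic length.

\begin{prop}\label{prop:series}
Let $A$ be a $K$-approximate subgroup of a nilpotent group. Then there are a subgroup $\Gamma$ with $[A:\Gamma]\le\qp$, an integer $n\le\pl$, and normal subgroups
\[
\{1\}=N_0\le H_1\le N_1\le\ldots\le H_n\le N_n\le H_{n+1}=\Gamma
\]
of $\Gamma$ such that each $H_j\subset A^4N_{j-1}$ and each $N_j/H_j$ is cyclic and central in $\Gamma/H_j$.
\end{prop}

\begin{proof}
Let $S$ be a $6$-core and start with $\Gamma_0=\langle S^2\rangle$. Suppose that the series has been built as far as $N_j$, with the required properties relative to a group $\Gamma_j=\langle N_j,S^2\cap\Gamma_j\rangle$. Let $Y$ and $Y'$ be the images of $S^2\cap\Gamma_j$ and $S^6\cap\Gamma_j$ in $\Gamma_j/N_j$. Then $Y$ generates this group and $Y^3\subset Y'$. If $Y'=Y$ then $Y=\Gamma_j/N_j$, and we stop with $\Gamma=H_{j+1}=\Gamma_j$.

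Otherwise, let $(Z_i)$ be the upper central series of $\Gamma_j/N_j$, and take $i\ge1$ minimal with $Y'\cap Z_i\not\subset Y$. The set $Y\cap Z_{i-1}=Y'\cap Z_{i-1}$ is closed under multiplication and under conjugation by $Y$, so it is a normal subgroup. Let $H_{j+1}\subset S^2N_j$ be its preimage. Choose $x_{j+1}\in S^6\cap\Gamma_j$ with image in $Z_i\setminus Y$, and let $C$ be the preimage in $\Gamma_j$ of the centraliser of $x_{j+1}H_{j+1}$.

Write $\tilde Z$ for the preimage of $Z_{i-1}$. For $a\in A^2\cap\Gamma_j$ the commutator $[x_{j+1},a]$ lies in $A^{28}\cap\tilde Z$, which is covered by $K^{27}2^k$ translates of $S^4\cap\tilde Z\subset H_{j+1}$. Hence $[A^2\cap\Gamma_j:C]\le\qp$. Put
\[
N_{j+1}=\langle x_{j+1}\rangle H_{j+1},\qquad\Gamma_{j+1}=\langle N_{j+1},S^2\cap C\rangle\le C.
\]
This extends the series, and $[A:\Gamma_{j+1}]\le\qp\cdot[A:\Gamma_j]$ by Lemma \ref{lem:core}(ii). Finally, $x_1,\ldots,x_j\in N_j$ whereas $x_{j+1}\notin N_jS^2N_j$. By Lemma \ref{lem:core}(iii) the process therefore stops within $k$ steps.
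\end{proof}

\section{Dense normal subgroups}\label{sec:dense}
We now show that a finite normal subgroup in which $A$ is dense can be shrunk into a \emph{fixed} power of $A$. The density affects only the other bounds.

\begin{prop}\label{prop:dense}
Let $A$ be a $K$-approximate subgroup of a nilpotent group $\Gamma$, and let $M\lhd\Gamma$ be finite with $|MA|\le K|A|$. Then there are $\Gamma'\le\Gamma$ and $M'\lhd\Gamma'$ such that $[A:\Gamma']\le\qp$, $M'\subset M\cap A^{10}$, and $(M\cap\Gamma')/M'$ has length at most $\pl$ in $\Gamma'$.
\end{prop}

We need an equivariant form of the classical fact that finite nilpotent groups are monomial. That fact was previously used in this subject by Sanders \cite{monomial}.

\begin{lemma}\label{lem:monomial}
Let $M$ be a finite normal subgroup of a nilpotent group $\Gamma$, and let $\rho$ be an irreducible complex representation of $M$ whose isomorphism class is $\Gamma$-invariant. Then there is a subgroup $\Gamma'$ of index $\dim\rho$ such that $\rho$ is induced from a $\Gamma'$-invariant linear character of $M\cap\Gamma'$.
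\end{lemma}

\begin{proof}
We induct on $\dim\rho$, and may assume that $\rho$ is faithful. If $M$ is central there is nothing to prove. If not, there is a non-central $g\in M$ that is central modulo $M\cap Z(\Gamma)$. Then $L=\langle g,M\cap Z(\Gamma)\rangle$ is abelian and normal in $\Gamma$.

The characters of $L$ occurring in $\rho$ form a single $M$-orbit, which is $\Gamma$-invariant. Its size $u$ exceeds $1$, because a faithful invariant character would make $L$ central. Let $\Gamma_1$ be the stabiliser of one of these characters, so $\Gamma_1$ has index $u$. By Clifford's theorem $\rho$ is induced from the irreducible representation of $M\cap\Gamma_1$ on the corresponding eigenspace. This representation is $\Gamma_1$-invariant and has dimension $(\dim\rho)/u$, so induction applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dense}]
Let $S$ be a $1$-core. Since $|S^mA|\le K^4|A|$, one of the sets $U=S^iA\subset A^5$ with $i<m$ satisfies $|SU|\le K^{4/m}|U|$. The unit vector $f=1_U/|U|^{1/2}\in\ell^2(\Gamma)$ then satisfies
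\begin{equation}\label{eq:folner}
\|gf-f\|\le1/20\qquad(g\in S^2).
\end{equation}
For a finite subgroup $N$ put $\beta(N)=\max_x|S\cap Nx|/|N|\le1$. Note that $\beta(M)\ge|S|/|MA^2|\ge1/\qp$.

Starting from $(\Gamma_0,M_0)=(\Gamma,M)$, we construct pairs $M_j\lhd\Gamma_j$. We shall show that either $M_j\subset A^{10}$, or there are $\Gamma_{j+1}\le\Gamma_j$ and $M_{j+1}\le M_j$ such that
\[
\beta(M_{j+1})\ge\tfrac32\beta(M_j),\qquad[A:\Gamma_{j+1}]\le\qp\cdot[A:\Gamma_j],
\]
and $(M_j\cap\Gamma_{j+1})/M_{j+1}$ is cyclic and central in $\Gamma_{j+1}/M_{j+1}$. The process must then stop within $\pl$ steps, and the last pair proves the proposition.

Decompose $f=\sum_\rho f_\rho$ into isotypic components for the left action of $M_j$. If $\|f-f_1\|\le1/2$ then every $g\in M_j$ has $\|gf-f\|\le1$, so $gU$ meets $U$ and $g\in A^{10}$. We may therefore assume that $\sum_{\rho\ne1}\|f_\rho\|^2>1/4$.

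Write $\beta=\beta(M_j)$. Choose $x\in S$ such that $B=Sx^{-1}\cap M_j$ has size $\beta|M_j|$, and put $T=S^2\cap\Gamma_j$. Call $\rho\ne1$ \emph{good} if $f_\rho\ne0$ and both $\E_{b\in B}\|(bf-f)_\rho\|^2$ and $\E_{t\in T}\|(tf-f)_\rho\|^2$ are at most $\|f_\rho\|^2/16$. By \eqref{eq:folner},
\[
\sum_{\rho\text{ good}}\|f_\rho\|^2\ge\frac14-\frac{32}{400}\ge\frac18.
\]
Every good $\rho$ satisfies $\|\E_{b\in B}\rho(b)\|_{\mathrm{op}}\ge3/4$, so Parseval's identity in $M_j$ gives $\sum_{\rho\text{ good}}\dim\rho\le2/\beta$. We may thus fix a good $\rho$ with $\|f_\rho\|^2\ge\beta/16$ and $\dim\rho\le2/\beta$.

We claim that the stabiliser $\Gamma^*$ of $\rho$ in $\Gamma_j$ is large. Put $\rho^t(g)=\rho(tgt^{-1})$, so that $(tf)_\rho=tf_{\rho^t}$. By Markov's inequality, at least three quarters of the elements $t\in T$ satisfy $\|f_{\rho^t}\|^2\ge\|f_\rho\|^2/4\ge\beta/64$. At most $64/\beta$ components of $f$ are this large, so $|S^4\cap\Gamma^*|\ge\beta|T|/100$. By \eqref{eq:slice} and Lemma \ref{lem:standard}(iii), $[A:\Gamma^*]\le\qp\cdot[A:\Gamma_j]$.

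Lemma \ref{lem:monomial} gives a subgroup $\Gamma^{**}$ of index at most $2/\beta$ in $\Gamma^*$, and a $\Gamma^{**}$-invariant linear character $\chi$ of $M_j\cap\Gamma^{**}$ inducing $\rho$. Let $N=\ker\chi$ and $n=[M_j:N]$. Then $\rho$ occurs in the orthogonal complement of the constants in $\ell^2(M_j/N)$.

On $\ell^2(M_j/N)$, averaging over $B$ is given by the doubly stochastic matrix $\Pi$ with entries $|B\cap yNz^{-1}|/|B|$. Suppose that all of these were at most $3/2n$, and let $J$ be the all-ones matrix. Then $\frac3{2n}J-\Pi$ would be non-negative with row and column sums $1/2$. Hence $\Pi$ would have norm at most $1/2$ on the complement of the constants, contradicting the goodness of $\rho$. So some $y,z\in M_j$ satisfy $|B\cap yNz^{-1}|\ge\frac32\beta|N|$. As $yNz^{-1}$ is a right coset of $yNy^{-1}$, we may take $M_{j+1}=yNy^{-1}$ and $\Gamma_{j+1}=y\Gamma^{**}y^{-1}$.
\end{proof}

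\section{Bounding the step}\label{sec:step}
The next result moves a finite factor below a central one. What matters is that the power of $A$ in its conclusion does not depend on $K'$.

\begin{prop}\label{prop:sink}
Let $K'\ge K$, and let $A$ be a $K$-approximate subgroup of a nilpotent group $\Gamma$. Let $Z\le M$ be normal subgroups, with $Z$ cyclic and central, and suppose that $M/Z$ is covered by $K'$ translates of the image of $A$. Then there are $\Gamma'\le\Gamma$ and $M'\lhd\Gamma'$ such that $[A:\Gamma']\le\qp(K')$, the group $M'$ lies in $M\cap A^{\pl(K)}$, and $(M\cap\Gamma')/M'$ has length at most $\pl(K')$ in $\Gamma'$.
\end{prop}

\begin{proof}
Let $S$ be a $160$-core of $A$. Apply Proposition \ref{prop:dense} in $\Gamma/Z$ to the image of $S^2$, with parameter $2^kK^4K'$. This gives $Z\le M_1\lhd\Gamma_1$ with $M_1\subset M\cap S^{20}Z$ and $[A:\Gamma_1]\le\qp(K')$, such that $(M\cap\Gamma_1)/M_1$ has length at most $\pl(K')$ in $\Gamma_1$. Put $\Gamma'=\langle M_1,S^2\cap\Gamma_1\rangle$. Then $[A:\Gamma']\le\qp(K')$, and $\Gamma'$ is generated by $Z$ and $T=S^{20}\cap\Gamma'$. Since $Z$ is central,
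\[
[g,t]\in S^{80}\qquad(g\in M_1,\ t\in T).
\]

Let $M_{u+1}=[M_u,\Gamma']$. We bound $M_2$ by adapting \cite[Proposition 4.1]{resid}. For each $t\in T$ the map $g\mapsto[g,t]M_{u+2}$ is a homomorphism on $M_u$, and the images of these maps generate the central factor $M_{u+1}/M_{u+2}$. There is therefore a series $\{1\}=D_0\le\ldots\le D_v=M_2$ of normal subgroups of $\Gamma'$ with $D_i\subset S^{80}D_{i-1}$ for each $i$.

Start with $j=0$. If $M_2\not\subset S^{80}D_j$, take $j'$ minimal with $D_{j'}\not\subset S^{80}D_j$. Then $D_{j'}\subset S^{160}D_j$, so there is an element of $S^{160}\cap D_{j'}$ outside $S^{80}D_j$, and hence outside $D_jS^2D_j$. Replace $j$ by $j'$ and repeat. By Lemma \ref{lem:core}(iii) this can happen at most $k$ times, so $M_2\subset S^{160(k+1)}\subset A^{\pl}$.

It remains to deal with the central factor $V=M_1/M_2$, which we write additively. Let $B$ be the image of $A^2\cap M_1$ in $V$, and let $C+P\subset4B$ be given by Theorem \ref{thm:sanders}. The preimage $M'$ of $C$ is normal in $\Gamma'$ and lies in $A^8M_2$. Now $M_1=(A^4\cap M_1)Z$, and by Ruzsa's lemma the image of $A^4\cap M_1$ is covered by $\qp$ translates of $C+2P$. Thus $C$, $P$ and the image of $Z$ generate a subgroup of index at most $\qp$ in $V$. It follows that $V/C$ is generated by $\pl$ elements, so $M_1/M'$ has length at most $\pl$.
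\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:subgroup}]
Take the series of Proposition \ref{prop:series}. Let $m_0\le\pl$ be the power appearing in Proposition \ref{prop:sink} for $K^3$-approximate groups, and put $m_1=2m_0+4$. For $j=n+1,n,\ldots,1$ we construct subgroups
\[
N_{j-1}\le M_j\lhd\Gamma_j\le\Gamma\qquad\text{with}\qquad M_j\subset A^{m_1}N_{j-1},
\]
starting from $M_{n+1}=\Gamma_{n+1}=\Gamma$.

Given these for some $j\ge2$, apply Proposition \ref{prop:sink} in $\Gamma_j/H_{j-1}$ to the image of $A^2\cap\Gamma_j$. We take $Z=N_{j-1}/H_{j-1}$, $M=M_j/H_{j-1}$ and $K'=K^{m_1}$. Let $\Gamma_{j-1}$ and $M_{j-1}$ be the preimages of the resulting groups. Then $M_{j-1}\subset A^{2m_0}H_{j-1}\subset A^{m_1}N_{j-2}$, as required.

Each step multiplies $[A:\Gamma_j]$ by at most $\qp$ and adds at most $\pl$ to the length of $\Gamma_j/M_j$, with implied constants independent of $j$. Hence $[A:\Gamma_1]\le\qp$, the group $\Gamma_1/M_1$ has length at most $\pl$, and $M_1\subset A^{m_1}$.

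Applying Proposition \ref{prop:dense} to $A^2\cap\Gamma_1$ and $M_1$, with parameter $K^{m_1+1}$, proves the theorem with $H\subset A^{20}$. To obtain $H\subset A^4$, apply this weaker statement to $S^2$, where $S$ is a $1$-core of $A$, and note that $S^{40}\subset A^4$.
\end{proof}

\section{Passage to a Lie ring}\label{sec:lie}
Fix $s\ge2$ and put
\[
q=(s!)^3,\qquad Q=q^{3s}.
\]
Let $\g$ be a Lie ring of step at most $s$, with bracket $\{\cdot,\cdot\}$. Define $x*y$ by the Baker--Campbell--Hausdorff formula for the bracket $q\{\cdot,\cdot\}$. This formula has integer coefficients when written in terms of $\{\cdot,\cdot\}$, so it makes $\g$ into a group. The $n$th power of $x$ is $nx$, and an ideal is a normal subgroup whose multiplicative and additive cosets coincide.

For $Y\subset\g$ we write $Y^n$ for the product set, $nY$ for the sumset and $n\cdot Y$ for the dilate. Iterated brackets are left-normed unless we say otherwise, and the \emph{size} of a linear combination is the sum of the absolute values of its coefficients. The following is proved in Appendix \ref{sec:identities}.

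\begin{lemma}\label{lem:identities}
Let $y_1,\ldots,y_n\in\g$.
\begin{enumerate}
\item The element $y_1*\cdots*y_n-\sum_iy_i$ is an integer combination, of size at most $(2n)^{s^{O(1)}}$, of brackets of weight at least $2$ in the $y_i$.
\item Let $z$ be an integer combination, of size at most $R$ with $R\ge2$, of brackets of weight at least $1$ in the $y_i$. Then $Qz$ is a group word of length at most $R^{s^{O(1)}}$ in the $y_i$. If every bracket involves one of $y_1,\ldots,y_u$, then $Qz$ lies in the normal closure of these elements in $\langle y_1,\ldots,y_n\rangle$.
\item Let $S\ni0$ be symmetric, and suppose that $n\ge2$ and $y_i\in S^c$ for all $i$. Then $Q\{y_1,\ldots,y_n\}$ is an integer combination, of size at most $(2c)^{s^{O(1)}}$, of conjugates by elements of $S^s$ of the group commutator of $y_1$ and $y_2$.
\end{enumerate}
\end{lemma}

We deduce a quantitative variant of the Mal'cev--Lazard correspondence; compare \cite[Chapter 6]{segal}.

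\begin{prop}\label{prop:lie}
Let $\Gamma$ have length at most $r$ and step at most $s$. Then there are a subgroup $\Gamma_0$ of index at most $Q^r$, a Lie ring $\g$ of step at most $s$ that is additively generated by $r$ elements, and a surjective homomorphism $\lambda:\Gamma_0\to(\g,*)$. The kernel of $\lambda$ has exponent dividing $Q$ and order at most $Q^r$.
\end{prop}

\begin{proof}
Write $\Gamma=F/N$, with $F$ finitely generated and free nilpotent of step $s$. Identify $F$ with a subset of its rational Mal'cev Lie algebra, and let $\{\cdot,\cdot\}$ be the bracket of that algebra divided by $q$. Let $\mathfrak L$ be the Lie ring generated by $F$ under $\{\cdot,\cdot\}$, and $\mathfrak I$ its ideal generated by $N$. The ring $\mathfrak L$ is already generated by a basis of $F$, so it is finitely generated as an additive group.

Lemma \ref{lem:identities}(ii) gives $Q\cdot\mathfrak L\subset F$ and $Q\cdot\mathfrak I\subset N$. The natural homomorphism $\lambda:\Gamma\to(\mathfrak L/\mathfrak I,*)$ therefore has kernel of exponent dividing $Q$, and its image contains the ideal $\g=Q\cdot(\mathfrak L/\mathfrak I)$. Put $\Gamma_0=\lambda^{-1}(\g)$, so that $\Gamma/\Gamma_0$ also has exponent dividing $Q$. Finally, for each prime $p$ the group $(\g/p\cdot\g,*)$ is a section of $\Gamma$ of exponent dividing $p$. It thus has order at most $p^r$, and so $\g$ is additively generated by $r$ elements.
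\end{proof}

\section{Polynomial growth}\label{sec:growth}
In this section and the next, $\g$ is a Lie ring of step at most $s$ that is additively generated by $r$ elements, where $s,r\le\pl$, and $A$ is a $K$-approximate subgroup of $(\g,*)$. Note that $Q^r\le\qp$, and that multiplication by $n$ is at most $n^r$-to-one on every additive section of $\g$.

Put $c_0=2s+4$ and $c_{j+1}=8c_j+2s$, and let $\ell=1+\lfloor\log s\rfloor$. Then $c=2(c_0+\ldots+c_\ell)$ is at most $s^{O(1)}$. Fix a $c$-core $S$ of $A$, so that $k\le\pl$. Let $E\supset S$ be the set of all brackets, of any weight, of elements of $S$. This set is finite and symmetric, and $\{E,E\}\subset2^sE$ by the Jacobi identity. Parts (i) and (ii) of Lemma \ref{lem:identities} give
\begin{equation}\label{eq:convert}
(nE)^{n'}\subset(2nn')^{s^{O(1)}}E,\qquad Q\cdot(nE)\subset S^{(2n)^{s^{O(1)}}}.
\end{equation}

\begin{prop}\label{prop:growth}
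For every $n\in\N$ we have $|nE|\le(2n)^{\pl}|A|$.
\end{prop}

\begin{proof}
Let $\g^{(j)}$ be the derived series of the Lie ring $\g$, so that $\g^{(0)}=\g$ and $\g^{(\ell)}=0$. Put $E_j=S^{c_j}\cap\g^{(j)}$, and fix $j<\ell$. The group commutator of two elements of $S^{2c_j}\cap\g^{(j)}$, conjugated by an element of $S^s$, lies in $E_{j+1}$. By parts (i) and (iii) of Lemma \ref{lem:identities} there is therefore an integer $R$, independent of $j$ and with $Q\le R\le\qp$, such that
\begin{equation}\label{eq:linearise}
Q\Big(y_1*\cdots*y_u-\sum_iy_i\Big)\in RE_{j+1}
\end{equation}
whenever $u\le2k+2$ and $y_i\in S^{2c_j}\cap\g^{(j)}$.

Choose a maximal sequence $x_1,\ldots,x_v\in S^{2c_j}\cap\g^{(j)}$ as in Lemma \ref{lem:core}(iii), so that $v\le k$, and put $X=\{\sum_i\varepsilon_ix_i:\varepsilon_i\in\{0,\pm1\}\}$. By maximality, if $y,y'\in E_j$ then $y*y'=w^{-1}*e*w'$ for some $w,w'\in W_v$ and $e\in S^2\cap\g^{(j)}\subset E_j$. Applying \eqref{eq:linearise} to both sides gives $Q\cdot(2E_j)\subset Q\cdot(E_j+X)+2RE_{j+1}$, and hence
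\[
Q\cdot(nE_j)\subset Q\cdot(E_j+nX)+2nRE_{j+1}.
\]
Let $U_j\subset E_j$ contain one representative of each coset of $\g^{(j+1)}$ meeting $E_j$. Every element of $E_j$ has the form $e*z$ with $e\in U_j$ and $z\in S^{2c_j}\cap\g^{(j+1)}\subset E_{j+1}$. Thus \eqref{eq:linearise} also gives $Q\cdot E_j\subset Q\cdot U_j+2RE_{j+1}$, and we conclude that
\[
|nE_j|\le Q^r(2n+1)^k|U_j|\,|4nRE_{j+1}|.
\]
We iterate this for $j=0,\ldots,\ell-1$. Since
\[
|U_0|\cdots|U_{\ell-1}|=|U_0*\cdots*U_{\ell-1}|\le|S^c|\le K^3|A|,
\]
we obtain $|nE_0|\le(2n)^{\pl}|A|$. Finally, Lemma \ref{lem:identities}(iii) gives $Q\cdot E\subset R'E_0$ for some $R'\le\qp$, so $|nE|\le Q^r|nR'E_0|$.
\end{proof}

\begin{corollary}\label{cor:prog}
The set $4E$ contains a progression $P_0$ of rank at most $\pl$ with $|P_0|\ge|A|/\qp$.
\end{corollary}

\begin{proof}
We have $|2E|\le\qp|A|\le\qp|E|$, so Theorem \ref{thm:sanders} applies to $E$. The finite subgroup it provides has at most $r$ generators, and so is itself a progression of rank at most $r$.
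\end{proof}

\section{Reduction of the rank}\label{sec:rank}
\begin{prop}\label{prop:rank}
There are a subring $\mathfrak h\le\g$, a finite ideal $I$ of $\mathfrak h$, and a progression $P_1\subset\mathfrak h$ of rank $O(\log K)$, such that $\mathfrak h/I$ has step $O(\log K)$, the set $I+P_1$ lies in $nE$ for some $n\le\qp$, and $|I+P_1|\ge|A|/\qp$.
\end{prop}

We lift part of $A$ to a Lie group, removing short relations in the spirit of \cite{tao-vu,tt}. We then bound the dimension by a Brunn--Minkowski inequality, as is done in \cite{bgt}. The inequality we need is that a compact subset $X$ of a $d$-dimensional connected, simply connected nilpotent Lie group satisfies $\vol(XX)\ge2^d\vol(X)$; see \cite{pozuelo}.

\begin{proof}
\emph{Step 1: a progression containing $E$.} Take $P_0$ from Corollary \ref{cor:prog}. Choose a maximal sequence $x_1,\ldots,x_u\in E$ for which the $2^u$ translates of $P_0$ by subset sums of the $x_i$ are disjoint. Then $2^u|P_0|\le|(u+4)E|$, so $u\le\pl$ by Proposition \ref{prop:growth}. By maximality $E\subset2P_0+\sum_i\{0,\pm x_i\}$. There are thus integers $D,n_0\le\pl$, a homomorphism $\theta:\Z^D\to\g$, and a norm $|v|=\max_i|v_i|/L_i$ on $\R^D$ with $L_i\in\N$, such that
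\[
E\subset\theta(\{v\in\Z^D:|v|\le1\})\subset n_0E.
\]
Fix $n_1\le\pl$ with $2^{n_1}\ge K|A|/|S|$, and put
\[
R=2^sn_0^2D^2,\qquad\kappa=100^{n_1+2},\qquad\Theta=8(qR\kappa)^s.
\]

\emph{Step 2: a Lie ring covering it.} By pigeonholing dimensions, there is $\tau\in[1,\Theta^D]$ such that the vectors of $\ker\theta$ of norm at most $\tau$ span the same subspace $V$ as those of norm at most $\Theta\tau$. Let $\Lambda=\Z^D/(V\cap\ker\theta)$ and $\mathfrak l=\R^D/V$. Give $\mathfrak l$ the quotient norm, and pull this back to a seminorm on $\Lambda$. The image of $\Lambda$ in $\mathfrak l$ is a lattice, and the kernel of $\Lambda\to\mathfrak l$ is the torsion subgroup $I_0$.

An element $v\in\Lambda$ has a representative in $\Z^D$ of norm at most $|v|+D\tau$. It follows that $\theta(v)\in\lceil|v|+D\tau\rceil n_0E$, and that
\begin{equation}\label{eq:faithful}
v\in\Lambda,\quad\theta(v)=0,\quad|v|\le\Theta\tau/2\qquad\Longrightarrow\qquad v=0.
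\end{equation}

Let $e_i$ be the standard basis of $\Z^D$. For $|a|\le L_i$ and $|b|\le L_j$, the element $ab\{\theta e_i,\theta e_j\}$ lies in $2^sn_0^2E$, so it has a lift to $\Lambda$ of seminorm at most $R/D^2$. By \eqref{eq:faithful} this lift is unique, and is additive in $a$ and in $b$ within the given range. The lift for $a=b=1$ therefore has seminorm at most $R/(D^2L_iL_j)$. These lifts define an alternating bilinear map $\{\cdot,\cdot\}:\Z^D\times\Z^D\to\Lambda$ that is compatible with $\theta$ and satisfies $|\{v,w\}|\le R|v||w|$.

If $v\in\ker\theta$ and $|v|\le\tau$ then $\{v,e_j\}=0$ by \eqref{eq:faithful}. Hence for any $v\in V\cap\ker\theta$ the element $\{v,e_j\}$ is torsion, and so it vanishes by \eqref{eq:faithful} again. Thus the bracket descends to $\Lambda$ and to $\mathfrak l$, with the same bound. Applying \eqref{eq:faithful} to the Jacobi identity and to brackets of weight $s+1$ in the $e_i$, we see that $\Lambda$ is a Lie ring of step at most $s$. The map $\theta:\Lambda\to\g$ is a homomorphism of Lie rings, and hence of groups.

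\emph{Step 3: a norm adapted to the group law.} Write $[\cdot,\cdot]=q\{\cdot,\cdot\}$. Assign the cost $\prod_i(|v_i|/\kappa)$ to an arbitrarily bracketed product of vectors $v_1,\ldots,v_t\in\mathfrak l$, where $t\ge1$. Let $\|v\|$ be the infimum of the total cost of a sum of such products equal to $v$. Then
\[
\|[v,w]\|\le\|v\|\|w\|,\qquad(qR\kappa)^{-s}|v|\le\|v\|\le|v|/\kappa.
\]
Dynkin's series for $v*w$ is majorised by $-\ln(2-e^{\|v\|+\|w\|})$. Consequently, for vectors of norm at most $1/10$,
\begin{equation}\label{eq:lipschitz}
\|v*w-v*w'\|\le2\|w-w'\|,\qquad\|v^{-1}*w*v\|\le2\|w\|.
\end{equation}
In particular $\|v*w\|\le\|v\|+2\|w\|$.

Put $B(t)=\{v\in\Lambda:\|v\|\le t\}$. By \eqref{eq:faithful}, $\theta$ is injective on $B(2)$, and we identify this set with its image. Then $S\subset B(1/\kappa)$ and $B(2)\subset nE$ for some $n\le\qp$. Hence $\delta=|S|/|B(2)|$ is at least $1/\qp$.

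\emph{Step 4: lifting $A$.} The function $a(t)=|A^2\cap B(t)|$ takes values between $|S|$ and $K|A|$ on $[1/\kappa,1]$. By the choice of $\kappa$, some $t\in[1/\kappa,10^{-4}]$ has $a(100t)\le2a(t)$. Let $Y=A^2\cap B(t)$, viewed in $\Lambda$. Then $Y^5\subset A^{10}\cap B(10t)$, which is covered by $K^9$ translates of $A^2\cap B(30t)$. Thus $|Y^5|\le2K^9|Y|$. By Ruzsa's lemma, $\tilde A=Y^2$ is a $2K^9$-approximate subgroup of $(\Lambda,*)$. It satisfies $|\tilde A|\ge|S|$ and $\tilde A^2\subset B(10^{-3})$.

\emph{Step 5: the dimension.} Put $n_2=1+\lceil\log(1/\delta)\rceil$ and $\eta=4^{-n_2}/(10^3D)$. Let $\mathfrak l_0$ be the span of the image of $B(\eta)$, let $d=\dim\mathfrak l_0$, and let $\Lambda_0$ be the preimage of $\mathfrak l_0$ in $\Lambda$. Since $[B(\eta),e_j]\subset B(\eta)$, both $\mathfrak l_0$ and $\Lambda_0$ are ideals.

Points in distinct cosets of $\Lambda_0$ are more than $\eta$ apart, so $N=[B(1):\Lambda_0]$ is at most $(1+2/\eta)^D\le\qp$. Put $B_0=B(1)\cap\Lambda_0$ and $A_0=\tilde A^2\cap\Lambda_0$. Then $A_0$ is a $K_0$-approximate group with $K_0=(2K^9)^3$. Since $N|B_0|\le|B(2)|$,
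\begin{equation}\label{eq:density}
|B_0|\ge|A_0|\ge|S|/N\ge\delta|B_0|.
\end{equation}

Use bars for images in $\mathfrak l_0$, and let $\Omega_u$ be the closed ball of radius $u$ there. Normalise Lebesgue measure, which is also a Haar measure for $*$, so that $\overline{\Lambda_0}$ has covolume $1$. This lattice has an additive fundamental domain inside $\Omega_{D\eta}$.

Let $X_u=\overline{A_0}*\Omega_u$. For $u\le1/100$, \eqref{eq:lipschitz} gives $X_u*X_u\subset\overline{A_0}^{\,2}*\Omega_{4u}$. The Brunn--Minkowski inequality therefore yields
\[
2^d\vol(X_u)\le K_0\vol(X_{4u}).
\]
We apply this $n_2$ times, starting from $u=2D\eta$. The first set contains $\overline{A_0}+\Omega_{D\eta}$ by \eqref{eq:lipschitz}, so it has volume at least $|A_0|/|I_0|$. The last set lies in $\Omega_{1/2}$, so it has volume at most $|B_0|/|I_0|$. By \eqref{eq:density} we get $(2^d/K_0)^{n_2}\le1/\delta\le2^{n_2}$. Thus $2^d\le2K_0$, and $d=O(\log K)$.

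\emph{Step 6: the progression.} Let $v_1,\ldots,v_d\in\Lambda_0$ have independent images attaining the successive minima $\mu_i\le\eta$ of $\overline{\Lambda_0}$. Put $P'=\{\sum_il_iv_i:|l_i|\le1/(D\mu_i)\}$, so that $I_0+P'\subset B_0$. By Minkowski's second theorem, $|\overline{B_0}|\le\vol(\Omega_2)\le4^d/\prod_i\mu_i$. Together with \eqref{eq:density} this gives
\[
|I_0+P'|\ge|I_0|\prod_i\frac1{D\mu_i}\ge\frac{|B_0|}{(4D)^d}\ge\frac{|A|}{\qp}.
\]
The Lie ring $\Lambda_0/I_0$ embeds in $\mathfrak l_0$, so it has step at most $d$. We may therefore take $\mathfrak h$, $I$ and $P_1$ to be the images under $\theta$ of $\Lambda_0$, $I_0$ and $P'$.
\end{proof}

\section{Conclusion of the proofs}\label{sec:conclusion}
We first convert a progression into a nilprogression, keeping the notation of Section \ref{sec:growth}.

\begin{lemma}\label{lem:nilprog}
Let $I$ be a finite ideal of a subring $\mathfrak h\le\g$, and let $P_1\subset\mathfrak h$ be a progression with generators $v_1,\ldots,v_d$ and lengths $L$, where $d\le\pl$. Suppose that $I+P_1\subset nE$ with $n\le\qp$, and that $|I+P_1|\ge|A|/\qp$. Then there is an integer $C\le(2d)^{s^{O(1)}}$ such that $P=P^*(v;CL)$ satisfies $|I*P|\le\qp|A|$, and $A$ is covered by $\qp$ translates of $I*P$.
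\end{lemma}

\begin{proof}
Lemma \ref{lem:identities}(ii), applied to the elements $l_iv_i$, gives $C_1\le(2d)^{s^{O(1)}}$ such that $P_2=P^*(v;C_1L)$ contains $Q\cdot P_1$. Working in $\mathfrak h/I$, we see that $|I*P_2|\ge|I+P_1|/Q^r\ge|A|/\qp$.

Take $C=2C_1$, so that $P_2^2\subset P$. By Proposition \ref{prop:equiv} we have $P\subset P_1^{\qp}$. Hence \eqref{eq:convert} and Proposition \ref{prop:growth} give $|S^2*I*P|\le\qp|A|$. By Ruzsa's lemma $S^2$ is covered by $\qp$ translates of $(I*P_2)^2\subset I*P$, and therefore so is $A$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:power}]
Let $H_0\lhd\Gamma$ be given by Theorem \ref{thm:subgroup}, and let $s\le\pl$ be the larger of $2$ and the step of $\Gamma/H_0$. Proposition \ref{prop:lie} gives a subgroup $\Gamma_0\ge H_0$ with $[A:\Gamma_0]\le\qp$, and a surjection $\lambda:\Gamma_0\to(\g,*)$. Its kernel $T$ contains $H_0$, and $T/H_0$ has exponent dividing $Q$ and order at most $\qp$. We apply Sections \ref{sec:growth} and \ref{sec:rank} to the $K^3$-approximate group $A'=\lambda(A^2\cap\Gamma_0)$.

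Since $|H_0||A'|\le|A^6|$, a subset of $\g$ of size at most $\qp|A'|$ has a preimage of size at most $\qp|A|$. Moreover, if $\qp$ translates of a subset of $\g$ cover $A'$, then $\qp$ translates of its preimage cover $A$. Theorem \ref{thm:main} therefore follows from Proposition \ref{prop:rank} and Lemma \ref{lem:nilprog}, on taking $H=\lambda^{-1}(I)$ and lifting the generators arbitrarily.

For Theorem \ref{thm:power}, let $P_0\subset4E$ be given by Corollary \ref{cor:prog}, with generators $v_1,\ldots,v_d$ and lengths $L$. Choose $y_i\in\lambda^{-1}(Qv_i)$ and put $x_i=y_i^{Q^2}$. If $|l|\le L_i$, then \eqref{eq:convert} gives $y_i^l=at$ with $t\in T$ and $a\in A^{m_1}\cap\Gamma_0$, where $m_1\le2^{s^{O(1)}}$. The binomial coefficients $\binom{Q^2}{j}$ with $1\le j\le s$ are divisible by $Q$. The Hall--Petresco formula therefore gives $(at)^{Q^2}\equiv a^{Q^2}$ modulo $H_0$, and so
\begin{equation}\label{eq:powers}
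x_i^l\in A^{m_1Q^2}H_0\qquad(|l|\le L_i).
\end{equation}
Apply Lemma \ref{lem:nilprog} with $I=0$ and $P_1=Q^3\cdot P_0$, whose generators are the $\lambda(x_i)$. As $|T/H_0|\le\qp$, the set $H_0P^*(x;CL)$ satisfies the cardinality and covering bounds. By \eqref{eq:powers} and Proposition \ref{prop:equiv}, applied in $\Gamma/H_0$, it lies in $A^m$ with $m\le(\log2K)^{s^{O(1)}}$. This is at most $\qp$ because $s\le\pl$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:contain}]
We may assume that $A$ generates the ambient group. Take $HP$, with $P=P^*(x;L)$, from Theorem \ref{thm:power}. By \cite[Proposition 7.3]{nilp.frei}, the subgroup $H\subset A^4$ lies in a normal subgroup $N\subset A^{K^{O_s(1)}}$.

The set $B=A^2\cap HP^2$ has size at least $|A|/\qp$. Chang's lemma \cite[Proposition 2.4]{nilp.frei} therefore gives $t\le\pl$ sets $S_i\subset A$, each of size $O(K)$, such that
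\[
A\subset S_{t-1}^{-1}\cdots S_1^{-1}B^{-1}BS_1\cdots S_t.
\]
Let $y$ list the $x_i$, with lengths $4L_i$, followed by the elements of each $S_i$, with length $2$. Writing $L'$ for these lengths, we have $A\subset NP^*(y;L')$ and $P_\ord(y;L')\subset A^{K^{O_s(1)}}$. Proposition \ref{prop:equiv} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:resid}]
Let $r\le\pl$ be the bound on the length in Theorem \ref{thm:subgroup}. Choose a homomorphism $\pi$ to a nilpotent group that is injective on $A^{4^{r+2}}$, and let $\bar H\lhd\bar\Gamma$ be given by that theorem for $\pi(A)$. Put $H=A^4\cap\pi^{-1}(\bar H)$ and $T=A^2\cap\pi^{-1}(\bar\Gamma)$.

By injectivity, $H$ is a subgroup normalised by $T$, and it contains every simple commutator of weight $r+1$ in elements of $T$. So if $\Gamma=\langle T,H\rangle$ then $\Gamma/H$ is nilpotent. Also $|T|\ge|A|/\qp$, so $[A:\Gamma]\le\qp$. Now apply Theorem \ref{thm:main} to the image of $A^2\cap\Gamma$ in $\Gamma/H$ and take preimages, using $H\subset A^4$ for the cardinality bound.
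\end{proof}

\appendix
\section{Identities in nilpotent Lie rings}\label{sec:identities}
Here we prove Lemma \ref{lem:identities}. Identities of this type go back to Lazard; see also \cite{bg}. We need to keep track of their dependence on $s$.

Free nilpotent Lie rings are torsion free, so it suffices to work in the free $s$-step Lie algebra over $\mathbb Q$, with bracket $[\cdot,\cdot]=q\{\cdot,\cdot\}$. Embed it in the free associative algebra on its generators $X_i$, truncated above degree $s$. In this appendix $\log$ and $\exp$ denote the formal power series. Let $\mathcal O$ be the non-unital subring of elements with zero constant term whose degree-$t$ coefficients lie in $\frac1{t!}\Z$. Every word in the $e^{\pm X_i}$ lies in $1+\mathcal O$.

For a sequence of indices $J$, write $X_J$ for the corresponding monomial, $[J]$ for the bracket, and $g_J$ for the simple group commutator of the $e^{X_i}$. The Dynkin--Specht--Wever lemma states that a homogeneous Lie element $\sum_Ju_JX_J$ of degree $t$ equals $\frac1t\sum_Ju_J[J]$.

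\begin{proof}[Proof of (i)]
If $w$ is a word of length $n$, then the degree-$t$ part of $\log w$ has size at most $(2n)^t$ and coefficients in $(t!)^{-2}\Z$. It is therefore a combination of the $[J]$, of size at most $(2n)^t$, with coefficients in $q^{-1}\Z$. For $t\ge2$, passing to the bracket $\{\cdot,\cdot\}$ multiplies the coefficients by $q^{t-1}$. This proves (i), and also shows that $*$ is defined over $\Z$.
\end{proof}

\begin{proof}[Proof of (ii)]
We have $Qz=q^{2s}z'$ for an integer combination $z'$ of the $[J]$, so $u=\exp(Qz)$ lies in $1+(q^{2s}/s!)\mathcal O$. We remove the terms of $u-1$ one degree at a time. For $\tau>0$, let $\|\cdot\|_\tau$ be the submultiplicative $\ell^1$-norm in which a monomial of degree $t$ has weight $\tau^t$. Initially $\|u-1\|_\tau\le1$ with $\tau=1/(4QR)$.

Suppose that $u\in1+D\mathcal O$ with $q\mid D$, that $\log u$ is a Lie element, that $u-1$ has no terms of degree less than $j$, and that $\|u-1\|_\tau\le1$ with $\tau\le1$. The degree-$j$ part of $u$ is $\sum_Jc_J[J]$, where the $c_J$ are integers divisible by $D/(s!)^2$ and $\sum_J|c_J|\le\tau^{-j}$. Put $v=\prod_Jg_J^{c_J}$. Then $v^{-1}u-1$ has no terms of degree at most $j$. Since $g_J^{c}=\sum_{i\le s}\binom ci(g_J-1)^i$ and $\binom ci\in(c/s!)\Z$ for $1\le i\le s$, we have $v^{-1}u\in1+(D/q)\mathcal O$.

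The word $g_J$ has length at most $4^j$, and $g_J^{\pm1}-1$ begins in degree $j$. Hence $\|g_J^{\pm1}-1\|_{\tau'}\le2(4^j\tau')^j$ whenever $\tau'\le4^{-j}$. With $\tau'=\tau/(10\cdot4^s)$ this gives $\|v^{-1}-1\|_{\tau'}\le e^{1/5}-1$. Also $\|u-1\|_{\tau'}\le1/10$, and so $\|v^{-1}u-1\|_{\tau'}\le1$.

After $s$ such steps we have written $\exp(Qz)$ as a word. The word $v$ at each step has length at most $4^j\tau^{-j}\le R^{s^{O(1)}}$, as required. Finally, if setting certain generators to zero kills $z$, then it kills the resulting element of the free nilpotent group. That element therefore lies in their normal closure.
\end{proof}

\begin{proof}[Proof of (iii)]
Write each $y_i$ as a word of length $c$ in elements of $S$, and replace the letters by free generators. We may assume that $n\le s$. Let $z$ be the logarithm of the group commutator of $y_1$ and $y_2$. By the proof of (i), $z=(1+\Phi)[y_1,y_2]$, where $\Phi$ is a polynomial in $\ad y_1$ and $\ad y_2$ with no constant term, coefficients in $q^{-1}\Z$ and size $e^{O(s)}$. Thus
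\[
\{y_1,\ldots,y_n\}=\pm q^{1-n}\ad y_n\cdots\ad y_3\sum_{i<s}(-\Phi)^iz.
\]
For a letter $a$ put $\Delta_a=\Ad(a)-1$. Any product of $s$ of these operators vanishes. Each $\ad y_i$ is the logarithm of a product of $c$ operators $1+\Delta_a$. It is therefore a polynomial in the $\Delta_a$ with no constant term, coefficients in $(s!)^{-1}\Z$ and size at most $s(2c)^s$.

It follows that the operator applied to $z$ above is a polynomial of degree less than $s$ in the $\Delta_a$. Its size is at most $(2c)^{s^{O(1)}}$, and its denominators divide $q^{2s}(s!)^s$, and hence $Q$. Expanding each $\Delta_a=\Ad(a)-1$ expresses it as a combination of operators $\Ad(w)$ with $w\in S^s$, which proves (iii).
\end{proof}

\begin{thebibliography}{99}
\bibitem{bg} E. Breuillard and B. Green. Approximate groups, I: the torsion-free nilpotent case, \textit{J. Inst. Math. Jussieu} \textbf{10} (2011), 37--57.
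\bibitem{bgt} E. Breuillard, B. Green and T. Tao. The structure of approximate groups, \textit{Publ. Math. IHES} \textbf{116} (2012), 115--221.
\bibitem{nfdl} E. Breuillard, B. Green and T. Tao. A nilpotent Freiman dimension lemma, arXiv:1112.4174.
\bibitem{chang} M.-C. Chang. A polynomial bound in Freiman's theorem, \textit{Duke Math. J.} \textbf{113} (2002), 399--419.
\bibitem{cs} E. Croot and O. Sisask. A probabilistic technique for finding almost-periods of convolutions, \textit{Geom. Funct. Anal.} \textbf{20} (2010), 1367--1396.
\bibitem{fkp} D. Fisher, N. H. Katz and I. Peng. Approximate multiplicative groups in nilpotent Lie groups, \textit{Proc. Amer. Math. Soc.} \textbf{138} (2010), 1575--1580.
\bibitem{green-ruzsa} B. Green and I. Z. Ruzsa. Freiman's theorem in an arbitrary abelian group, \textit{J. Lond. Math. Soc.} \textbf{75} (2007), 163--175.
\bibitem{lovett-regev} S. Lovett and O. Regev. A counterexample to a strong variant of the polynomial Freiman--Ruzsa conjecture in Euclidean space, \textit{Discrete Anal.} (2017), Paper No. 8.
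\bibitem{pozuelo} J. Pozuelo. A direct proof of the Brunn--Minkowski inequality in nilpotent Lie groups, \textit{J. Math. Anal. Appl.} \textbf{515} (2022), 126427.
\bibitem{raghavan} R. Raghavan. Improved bounds for the Freiman--Ruzsa theorem, arXiv:2512.11217.
\bibitem{monomial} T. Sanders. From polynomial growth to metric balls in monomial groups, preprint (2009).
\bibitem{sanders} T. Sanders. On the Bogolyubov--Ruzsa lemma, \textit{Anal. PDE} \textbf{5} (2012), 627--655.
\bibitem{segal} D. Segal. \textit{Polycyclic groups}, Cambridge University Press (1983).
\bibitem{tao-vu} T. Tao and V. Vu. John-type theorems for generalized arithmetic progressions and iterated sumsets, \textit{Adv. Math.} \textbf{219} (2008), 428--449.
\bibitem{tt} R. Tessera and M. Tointon. Properness of nilprogressions and the persistence of polynomial growth of given degree, arXiv:1612.05152.
\bibitem{nilp.frei} M. Tointon. Freiman's theorem in an arbitrary nilpotent group, \textit{Proc. Lond. Math. Soc.} \textbf{109} (2014), 318--352; arXiv:1211.3989.
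\bibitem{resid} M. Tointon. Approximate subgroups of residually nilpotent groups, arXiv:1509.03876.
\bibitem{polylog} M. Tointon. Polylogarithmic bounds in the nilpotent Freiman theorem, arXiv:1812.06735.
\end{thebibliography}
\end{document}
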